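# Non-mean-field critical exponents of the Ising model on a one-dimensional network with distance-dependent connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze the Ising model on a quenched one-dimensional network in which vertices at distance $l>1$ are connected independently with probability $\Theta(l)\sim l^{-m}$. For $1<m<2$ we prove that the transition is continuous and that the averaged critical correlation decays as $l^{m-2}$. For $3/2<m<2$ we also determine the critical isotherm and the critical finite-size scaling up to constant factors. The isotherm exponent is $\delta=m/(2-m)$, the order parameter on a ring of $N$ vertices is of order $N^{-(2-m)/2}$, and the susceptibility is of order $N^{m-1}$. The mean-field law $N^{-1/4}$, proposed from simulations for all $m<2$, holds at no temperature in this range. The proofs use neither weak disorder nor replicas.

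## I. Introduction

A ring with random shortcuts is the simplest small-world network [1]. If long shortcuts are harder to form than short ones, a natural choice is to join vertices at distance $l>1$ with probability

$$\Theta(l)\sim l^{-m}. \tag{1}$$

The shortest paths of such networks were studied in Ref. [2]. For $m>1$ the infinite network is known in probability theory as long-range percolation.

Two Monte Carlo studies of the Ising model on these networks reached different conclusions. Chatterjee and Sen [3] found exponents that vary with $m$ for $1<m<2$. Chang, Sun and Cai [4] simulated larger networks and examined the crossings of $N^{1/4}[\langle M\rangle]$, where $M$ is the order parameter, $\langle\cdots\rangle$ the thermal average and $[\cdots]$ the network average. They concluded that the transition is mean-field for all $0<m<2$. Neither picture agrees with the pure chain with couplings $l^{-m}$, for which the renormalization group places the boundary at $m=3/2$ [5].

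The rigorous results known to us do not decide the question. Mean-field behavior has been proved on locally tree-like random graphs [6] and for the pure chain with $m<3/2$ [7]. The latter proof uses reflection positivity, which a quenched network lacks. Just beyond the mean-field boundary there is a rigorous expansion for weakly coupled pure $\varphi^4$ models [8], while disordered long-range magnets have been treated by field theory [9]. The closest non-perturbative results concern long-range percolation itself. Its critical two-point function was found by Hutchcroft and by Bäumler and Berger [10–12], and its non-classical exponent $\delta$ by Hutchcroft [13].

In this paper we prove that the quenched Ising model with $3/2<m<2$ has

$$\frac{\beta}{\bar\nu}=\frac{2-m}{2},\qquad \frac{\gamma}{\bar\nu}=m-1,\qquad \delta=\frac{m}{2-m},\qquad \eta=3-m. \tag{2}$$

The first two ratios denote the finite-size exponents of the order parameter and the susceptibility at $T_c$. Their mean-field values are $1/4$ and $1/2$. The value of $\eta$ holds for all $1<m<2$. To our knowledge none of these values has been proved before for the quenched model.

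As in Ref. [13], we follow the system while a cut-off on the connection length is removed. Two further ingredients handle the spins and the disorder. Several classical correlation inequalities turn out to survive the network average in factorized form. The Lee–Yang theorem then carries a bound on the magnetization from one length scale to the next.

Section II defines the model and derives the inequalities. Section III states and proves the results, and Section IV concludes.

## II. Ising model and correlation inequalities

### A. The model

Throughout, $1<m<2$ and $a=m-1$. Nearest neighbors of $\mathbb Z$ are always connected. Each pair at distance $l\ge2$ is connected independently with probability

$$\Theta(l)=1-e^{-\lambda(l)},\qquad c_0l^{-m}\le\lambda(l)\le C_0l^{-m}, \tag{3}$$

where $c_0,C_0>0$ are arbitrary. We call $\lambda$ the rate and write $p_{xy}$ for the connection probability of a pair. On the ring of $N$ vertices we allow any rates with

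$$\lambda_N(l)\ge\lambda(l),\qquad \sum_{2\le l\le N/2}\big(\lambda_N(l)-\lambda(l)\big)\le C_0N^{-a}. \tag{4}$$

This includes $\Theta_N(l)=l^{-m}/\sum_{2\le j\le N/2}j^{-m}$, which has the length distribution and the density of shortcuts used in Ref. [4]. There each vertex sends out exactly one shortcut. Here it sends out one on average, and our proofs use the independence of the pairs.

A spin configuration has weight $\exp\big(K\sum_{(x,y)}\sigma_x\sigma_y+hS\big)$. The sum runs over the connections, $K=J/k_BT$, $h\ge0$ and $S=\sum_x\sigma_x$. Put $t=\tanh K$ and

$$\tau(x,y)=[\langle\sigma_x\sigma_y\rangle_0],\qquad \Phi_x(h)=[\langle\sigma_x\rangle_h],\qquad \mathcal F(h)=[\ln\langle e^{hS}\rangle_0].$$

A prime denotes $\partial_h$, so that $\mathcal F'=\sum_x\Phi_x$. We write $\tau_B$ for the correlation in the network restricted to a set $B$. On $\mathbb Z$, $\tau$ and $\Phi=\Phi_x$ are increasing limits over intervals. The susceptibility is $\chi=\sum_x\tau(0,x)$, and the critical coupling is

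$$K_c=\sup\{K:\Phi(0+)=0\}.$$

On the ring, $M=|S|/N$ is averaged in zero field and $\chi_N=N[\langle M^2\rangle]$.

The positive constants $c,C$ may change from line to line but do not depend on lengths or fields. The symbol $\asymp$ means equality up to such constants.

### B. Standard tools

We use the following facts.

* **Griffiths and GHS inequalities** [14]. Products of spins have nonnegative means and covariances, so their means increase with the couplings and with $h$. The function $\langle\sigma_x\rangle_h$ is concave for $h\ge0$.
* **Harris inequality** [15]. Increasing functions of independent variables are positively correlated.
* **Lee–Yang theorem** [16]. All zeros of $h\mapsto\langle e^{hS}\rangle_0$ are purely imaginary.
* **Fortuin–Kasteleyn (FK) representation** [17]. At $h=0$ the spins are obtained by giving independent signs to the FK clusters. Given all other connections, each connection is open with probability at least $t$. Given the state of some connections, the rest dominate the FK configuration in which those connections are deleted.

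The last fact gives a *merging bound*. Take two disjoint sets with $tp_{xy}\ge q$ for every pair between them. The averaged FK configuration dominates one in which the two sets are sampled independently and each pair between them is then opened with probability $q$. Clusters of sizes $\xi_1,\xi_2$ in the two sets are then joined with probability at least $1-e^{-q\xi_1\xi_2}$.

### C. Inequalities for network averages

In this subsection the vertex set is finite and the pairs are independent, with arbitrary probabilities $p_{xy}$. For fixed couplings, the next three bounds are Newman's Gaussian inequality [18], the Simon–Lieb inequality [19] and the GHS inequality. What we need is that each factor on the right is averaged separately.

**Lemma 1.** Let $\mathcal E$ be a set of pairs, and let $\tilde\tau$ refer to the network with $\mathcal E$ deleted. Then

$$[\langle\sigma_x\sigma_y\sigma_z\sigma_w\rangle_0]\le\tau(x,y)\tau(z,w)+\tau(x,z)\tau(y,w)+\tau(x,w)\tau(y,z), \tag{5}$$

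$$\tau(x,z)\le\tilde\tau(x,z)+\sum_{(u,v):\,uv\in\mathcal E}\tilde\tau(x,u)\,tp_{uv}\,\tau(v,z), \tag{6}$$

$$[\partial_h\langle\sigma_x\sigma_y\rangle_h]\le(\Phi_x\Phi_y)'. \tag{7}$$

*Proof.* We use a walk expansion of the type introduced in Ref. [20]. At $h=0$ we have $\langle\sigma_U\rangle=Z(U)/Z(\emptyset)$. Here $\sigma_U=\prod_{x\in U}\sigma_x$, and $Z(U)$ is the sum of $t^{|E|}$ over the sets $E$ of connections whose odd-degree vertices form $U$.

Fix an order on all pairs and start a walk at $x\in U$. At each step, inspect in order the uninspected pairs at the current vertex until one belonging to $E$ is found, and cross it. By parity the walk cannot get stuck before it reaches $U\setminus\{x\}$. A walk $\omega$ determines its set $\bar\omega$ of inspected pairs. The sets $E$ whose walk begins with $\omega:x\to v$ contribute to $\langle\sigma_U\rangle$ the amount

$$\rho(\omega)\,\langle\sigma_U\sigma_x\sigma_v\rangle_{\setminus\bar\omega},\qquad \rho(\omega)=t^{|\omega|}\,\mathbf 1(\omega\text{ is present})\,\frac{Z_{\setminus\bar\omega}(\emptyset)}{Z(\emptyset)},$$

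where $\setminus\bar\omega$ means that these pairs are deleted. In particular $\langle\sigma_x\sigma_v\rangle=\sum\rho(\omega)$, summed over the walks from $x$ that visit $v$ only at their end.

Adding a connection $e$ multiplies $Z(\emptyset)$ by $1+t\langle\sigma_e\rangle$. By the Griffiths inequality, $\rho(\omega)$ therefore decreases when any connection outside $\omega$ is added. On the other hand, $\langle\sigma_W\rangle_{\setminus\bar\omega}$ is increasing and does not depend on the pairs in $\bar\omega$. We condition on those pairs and apply the Harris inequality to obtain

$$[\rho(\omega)\langle\sigma_W\rangle_{\setminus\bar\omega}]\le[\rho(\omega)]\,[\langle\sigma_W\rangle]. \tag{8}$$

For distinct points, stop the walk when it first reaches $\{y,z,w\}$ and use (8). This proves (5), which is trivial if two points coincide.

For (6) we may assume $x\ne z$. Put $\mathcal E$ first in the order, and stop the walk when it reaches $z$ or crosses a pair of $\mathcal E$. Walks that avoid $\mathcal E$ have $\rho\le\tilde\rho$ and give the first term. Every other walk consists of a walk $\omega_0:x\to u$ avoiding $\mathcal E$, followed by a step $uv\in\mathcal E$. By the choice of order, $\omega_0$ visits $u$ only at its end. Moreover

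$$\rho(\omega)\le t\,\mathbf 1(uv\text{ is present})\,\tilde\rho(\omega_0),$$

and the last two factors are independent. Now (8) gives (6).

For (7), with $x\neq y$, represent the field by a ghost vertex. By the switching lemma [20], the covariance $\langle\sigma_z;\sigma_U\rangle_h$ is the normalized weight of pairs of currents in whose sum $z$ is not connected to the ghost. The sources away from the ghost are $U\triangle\{z\}$ and $\emptyset$. The cluster $\mathcal C$ of $z$ then contains an odd number of points of $U$. Summing over $\mathcal C$ gives

$$\langle\sigma_z;\sigma_x\rangle_h=\sum_{\mathcal C\ni z,x}W_{zx}(\mathcal C),$$

$$\langle\sigma_z;\sigma_x\sigma_y\rangle_h=\sum_{\mathcal C\ni z,x;\ \mathcal C\not\ni y}W_{zx}(\mathcal C)\langle\sigma_y\rangle_{\mathcal C^c,h}+(x\leftrightarrow y).$$

Here $W_{zx}(\mathcal C)$ is the squared ratio of partition functions $(Z_{\mathcal C^c}/Z)^2$, times a nonnegative factor that depends only on pairs inside $\mathcal C$. As before, $W_{zx}(\mathcal C)$ decreases and $\langle\sigma_y\rangle_{\mathcal C^c,h}$ increases when connections are added inside $\mathcal C^c$. The average of their product is thus at most $[W_{zx}(\mathcal C)]\Phi_y$. Summing over $\mathcal C$ and $z$ proves (7). ∎

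Equation (5) and Hölder's inequality give

$$[\langle S^4\rangle_0]\le3[\langle S^2\rangle_0]^2,\qquad [\langle|S|\rangle_0]^2\le[\langle S^2\rangle_0]\le3[\langle|S|\rangle_0]^2. \tag{9}$$

Spin-flip symmetry, Jensen's inequality and the convexity of $\mathcal F$ give

$$h[\langle|S|\rangle_0]-1\le\mathcal F(h)\le h\mathcal F'(h). \tag{10}$$

**Lemma 2.** Let one pair $e=xy$ have probability $p=1-e^{-\lambda}$, and put $\Psi_x=[\langle\sigma_x\rangle_h/(1+\langle\sigma_x\rangle_h)]\ge\Phi_x/2$. Then

$$\partial_\lambda\mathcal F'\le t(\Phi_x\Phi_y)',\qquad \partial_\lambda\mathcal F\ge t\Psi_x\Psi_y-2\tau(x,y). \tag{11}$$

*Proof.* Let a superscript minus denote conditioning on the absence of $e$. Then

$$\partial_\lambda\mathcal F=(1-p)\big[\ln(1+t\langle\sigma_x\sigma_y\rangle_h)-\ln(1+t\langle\sigma_x\sigma_y\rangle_0)\big]^-.$$

Differentiate in $h$, drop the denominator and apply (7) to the conditioned network. The first bound follows because $\Phi_y^-\le\Phi_y$ and $(1-p)(\Phi_x^-)'\le\Phi_x'$.

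The same identity gives

$$\partial_\lambda\mathcal F\ge[\ln(1+t\langle\sigma_x\rangle_h\langle\sigma_y\rangle_h)]-tp-t\tau(x,y).$$

We have $tp\le\tau(x,y)$, and $\ln(1+tuv)\ge t\frac{u}{1+u}\frac{v}{1+v}$ for $u,v\ge0$. The Harris inequality now gives the second bound. ∎

## III. Results and Analysis

**Theorem.** Assume (3) and (4). Then $0<K_c<\infty$, and the following statements hold.

(a) For $1<m<2$ and $K=K_c$, the spontaneous magnetization vanishes and

$$\tau(0,x)\asymp|x|^{m-2}\qquad(x\ne0).$$

(b) For $3/2<m<2$, $K=K_c$, $0<h\le1$ and large $N$,

$$\Phi(h)\asymp h^{(2-m)/m},\qquad [\langle M\rangle]\asymp N^{-(2-m)/2},\qquad \chi_N\asymp N^{m-1}.$$

At every fixed temperature, $N^{1/4}[\langle M\rangle]$ tends either to $0$ or to $\infty$.

(c) For $m=3/2$, the three power laws in (b) hold with a correction $o(1)$ in the exponents. For $1<m<3/2$ and $K=K_c$, we have $\Phi(h)\le h^{1/3-o(1)}$ as $h\to0$.

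(d) As $K\uparrow K_c$, $\chi\ge c(K_c-K)^{-2(m-1)}$. In particular $\gamma=1$ is excluded for $m>3/2$.

We first treat intervals in zero field, then networks with a cut-off, and then the effect of a field.

### A. The susceptibility of an interval

Let $V(n)=[\langle S^2\rangle_0]$ for an interval of $n$ vertices. With $B_k=\{-k,\dots,k\}$, put

$$X(k)=\sum_{u\in B_k}\tau_{B_k}(0,u),\qquad \varphi(k)=\sum_{u\in B_k,\ v\notin B_k}\tau_{B_k}(0,u)\,tp_{uv}.$$

Summing over the middle third of an interval gives $nX(n)\le V(3n)$.

As in Ref. [21], $\varphi$ provides a finite-size criterion. In a finite volume, apply (6) to the pairs leaving $x+B_k$, sum over $z$ and maximize over $x$. This gives

$$\varphi(k)<1\quad\Longrightarrow\quad\chi\le\frac{X(k)}{1-\varphi(k)}. \tag{12}$$

The same bound holds on the ring and for networks with a cut-off. By concavity $\Phi(h)\le\chi h$, so $\varphi(k)<1$ implies $\Phi(0+)=0$. Since $\varphi(0)<1$ for small $K$, we have $K_c>0$.

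**Lemma 3.** $K_c$ is finite. At $K_c$ we have $V(n)\asymp n^m$ and $X(n)\asymp n^a$.

*Proof. A rough upper bound.* Suppose $K\ge K_0>0$ and $\Phi(0+)=0$. The constants below depend on $K$ only through $K_0$.

Let $R(n)$ be the mean size of the largest FK cluster in an interval of $n$ vertices. Apply the merging bound to two adjacent intervals, with $q=cn^{-m}$. Since $\min(\xi_1,\xi_2)e^{-q\xi_1\xi_2}\le q^{-1/2}$,

$$R(2n)\ge2R(n)-Cn^{m/2}.$$

By (10), $R(n)\le[\langle|S|\rangle_0]\le n\Phi(h)+1/h$ for every $h>0$, so $R(n)/n\to0$. Iterating the previous display therefore gives $R(n)\le Cn^{m/2}$.

The nearest-neighbor connections alone give $R(n)\ge nt^{n-1}$. For a large fixed $n$ the two bounds are incompatible as $K\to\infty$. Hence $K_c<\infty$. Since $V(n)$ is the mean sum of squared cluster sizes, we also have

$$V(n)\le nR(n)\le Cn^{1+m/2}. \tag{13}$$

*The sharp upper bound.* Divide $Ln$ vertices into $L\ge2$ intervals of length $n$. Give every pair between different intervals the rate $uq$, where $q=c_0(Ln)^{-m}$ and $0\le u\le1$. The original network dominates this one, and the intervals are now exchangeable. Summing (11) over the pairs between intervals gives

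$$\partial_u\mathcal F\ge\frac{tq}{16}(\mathcal F')^2-qV(Ln).$$

Along the line $h=(1-u)h_0$, completing the square yields

$$\frac{d\mathcal F}{du}\ge-\frac{4h_0^2}{tq}-qV(Ln).$$

At $u=1$ we have $\mathcal F=0$. At $u=0$ the intervals are independent, and we apply (9) and (10) to each. Thus

$$L\Big(h_0\sqrt{V(n)/3}-1\Big)\le\frac{4h_0^2}{tq}+qV(Ln).$$

Optimizing over $h_0$ gives

$$\frac{tL^2}{48}V(n)\le V(Ln)+\frac Lq.$$

Fix $L$ so that $tL^2/48\ge2L^{1+m/2}$, which is possible because $m<2$. Then

$$V(n)\le\frac{V(Ln)}{2L^{1+m/2}}+Cn^m.$$

On iteration the first term vanishes by (13). The other terms form a convergent geometric series, since $m<1+m/2$. Hence $V(n)\le Cn^m$ uniformly for $K_c/2\le K<K_c$. By continuity this also holds at $K_c$, and it implies $X(n)\le Cn^a$.

*The lower bound.* At $K_c$ we have $\varphi(k)\ge1$ for every $k$, since otherwise (12) would apply slightly above $K_c$. Following Ref. [11], we average over $k$.

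Let $\varphi_r$ be the quantity $\varphi$ for the network without connections longer than $r\le\infty$. A pair of length $l$ leaves $B_k$ for at most $\min(l,n+1)$ values of $k\in\{0,\dots,n\}$. Therefore

$$\min_{0\le k\le n}\varphi_r(k)\le C\,\frac{X(n)}{n}\,\min(r,n)^{1-a}. \tag{14}$$

Taking $r=\infty$ gives $X(n)\ge cn^a$, and hence $V(n)\ge cn^m$. ∎

### B. The cut-off and the correlation function

From now on $K=K_c$ unless stated otherwise. A subscript $r$ means that connections longer than $r$ are deleted. By (14) and Lemma 3, there is a fixed integer $\ell$ such that, for each $r$, some $k\le\ell r$ has $\varphi_r(k)\le1/2$. Then (12) gives

$$\chi_r\le Cr^a. \tag{15}$$

This argument involves only the vertices of $B_{k+r}$. It therefore also applies to the ring with rates $\lambda$ and cut-off $r$, provided $N>2(\ell+1)r$.

We now prove the estimate in (a), adapting the percolation argument of Ref. [12]. Applying (6) to the pairs with lengths in $(r,2r]$ gives

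$$\tau_{2r}(0,x)\le\tau_r(0,x)+Cr^{-m}\chi_r\chi_{2r}.$$

Summing over successive doublings, we find $\tau(0,x)\le\tau_r(0,x)+Cr^{a-1}$.

Let $f(n)=\sup_{|x|\ge n}\tau(0,x)$. For $n\ge4\ell$, take $r=\lfloor n/(4\ell)\rfloor$ and choose $k$ as above. Every connection of length at most $r$ that leaves $B_k$ ends within distance $n/2$ of the origin. So (6) gives $\tau_r(0,x)\le f(n/2)/2$ for $|x|\ge n$, and

$$f(n)\le\tfrac12f(n/2)+Cn^{a-1}.$$

Since $2^{1-a}/2<1$, it follows that $f(n)\le Cn^{a-1}$.

For the lower bound we may assume $|x|\ge3$. Let $n=\lfloor|x|/3\rfloor$. Let $\xi_1,\xi_2$ be the sizes of the FK clusters of $0$ and $x$, sampled independently in $B_n$ and $x+B_n$. Their mean is $X(n)$, and (5) gives

$$\mathbb E\,\xi_1^3\le[\langle\sigma_0S^3\rangle_0]\le3X(n)V(2n+1)\le CX(n)n^m.$$

Take $q=cn^{-m}$ with $c$ small. Then

$$\mathbb E\min(\xi_1,q^{-1/2})\ge\mathbb E(\xi_1-q\xi_1^3)\ge X(n)/2.$$

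The merging bound now gives

$$\tau(0,x)\ge\mathbb E\big(1-e^{-q\xi_1\xi_2}\big)\ge\frac q2\Big(\mathbb E\min(\xi_1,q^{-1/2})\Big)^2\ge cn^{a-1}.$$

### C. Removing the cut-off in a field

We work on the ring, where all averages are finite sums. Start from the nearest-neighbor connections. For $r=2,4,8,\dots$ in turn, raise the rates in the layer $r/2<l\le r$ proportionally from $0$ to $\lambda(l)$. Label the intermediate rates $\lambda^s$ by the interaction that is still missing,

$$s=2t\sum_{l=2}^{\infty}\big(\lambda(l)-\lambda^s(l)\big).$$

The parameter $s$ decreases from $s_0=2t\sum_l\lambda(l)$. While the layer ending at $r$ is being added, $s\asymp r^{-a}$ and $0\le-\partial_s\lambda^s(l)\le C/r$. By (15) there are constants $C_1,C_2$ such that

$$\chi(s)\le C_1/s\qquad\text{for } s_N\le s\le s_0,\quad s_N=C_2N^{-a}. \tag{16}$$

Let $F=\mathcal F/N$, so that $F'=\Phi$, and put $\theta=(1-a)/a$. Sum the second bound in (11) over the current layer. The correlation terms contribute at most $C\chi(s)/r\le Cs^\theta$, so

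$$-\partial_sF\ge\tfrac12\Psi^2-Cs^\theta. \tag{17}$$

The first bound in (11) gives a comparison of the type used in Ref. [22]. Suppose the rates of the ring are raised by $\Delta\lambda(l)\ge0$, with $2t\sum_l\Delta\lambda(l)\le b$. Then, for $h\ge0$ and $\mu>0$,

$$\Phi_{\rm old}(h+b\mu)\le\mu\quad\Longrightarrow\quad\Phi_{\rm new}(h)\le\mu. \tag{18}$$

To see this, interpolate linearly with a parameter $u\in[0,1]$. Then $\partial_u\Phi\le b\Phi\Phi'$ and $\Phi'>0$. For $\mu<1$, the field $H(u)$ at which $\Phi=\mu$ therefore satisfies $dH/du\ge-b\mu$, which proves (18). For $\mu\ge1$ the claim is trivial.

The rest of the argument concerns the function

$$A(s,h)=h/\Phi(s,h).$$

**Lemma 4.** $A(s,h)$ is an increasing and concave function of $h^2$.

*Proof.* We use the Lee–Yang product formula, as in Ref. [23]. For each network, $\langle e^{hS}\rangle_0$ is an even entire function of exponential type with imaginary zeros. It therefore equals $\prod_j(1+h^2/y_j^2)$ with real $y_j$. Taking the logarithmic derivative and averaging, we get

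$$\frac1A=G(h^2),\qquad G(v)=\Big[\sum_j\frac{2}{v+y_j^2}\Big].$$

The function $G$ is decreasing. The Cauchy–Schwarz inequality gives $2(\partial_vG)^2\le G\,\partial_v^2G$, which says that $1/G$ is concave. ∎

Equation (16) gives $A\ge s/C_1$. The next lemma brings the constant arbitrarily close to one when the field is a large multiple of $s^{1+\theta/2}$.

**Lemma 5.** For every $\epsilon\in(0,1)$ there is a constant $D$, independent of $N$, such that

$$A(s,Ds^{1+\theta/2})\ge(1-\epsilon)s\qquad\text{for }Ds_N\le s\le s_0.$$

*Proof.* Write $D=e^\Lambda$ and fix $s_*\in[Ds_N,s_0]$. Put $h_1=s_*^{1+\theta/2}$, $h_2=Dh_1$ and

$$g(s)=\frac2\Lambda\int_{h_1}^{h_2}F(s,h)\frac{dh}{h^3}.$$

Since $\Phi/h$ decreases from $\chi$, we have $\Phi(s,h_2)/h_2\le g(s)\le\chi(s)$.

We first compare $\Psi$ with $\Phi$. For a fixed network let $\hat\chi=\sum_x\langle\sigma_0\sigma_x\rangle_0$. Concavity gives $\langle\sigma_0\rangle_h\le\min(1,h\hat\chi)$. Hence

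$$\int_0^\infty(\Phi-\Psi)\frac{dh}{h^2}\le\Big[\int_0^\infty\min(1,h\hat\chi)^2\frac{dh}{h^2}\Big]=2\chi.$$

Integration by parts, with $0\le F\le\chi h^2/2$, gives $\int_{h_1}^{h_2}\Phi h^{-2}dh\ge\Lambda g-\chi/2$.

Consider the probability measure $dh/(\Lambda h)$ on $[h_1,h_2]$. By the last two bounds, the mean of $\Psi/h$ is at least $g-3\chi/\Lambda$. Since $v^2\ge2vg-g^2$ for every $v$, the mean of $(\Psi/h)^2$ is at least $g^2-6\chi^2/\Lambda$. Equations (16) and (17) now give, for $s_N\le s\le s_*$,

$$-\frac{dg}{ds}\ge g^2-\frac{6\chi^2}{\Lambda}-\frac{Cs^\theta}{\Lambda h_1^2}\ge g^2-\frac{C_3}{\Lambda s^2},$$

where $C_3$ does not depend on $\Lambda$. In terms of $\zeta=sg$ and $u=\ln(s_*/s)$, this reads

$$\frac{d\zeta}{du}\ge\zeta^2-\zeta-\frac{C_3}{\Lambda}\qquad(0\le u\le\Lambda).$$

Choose $\Lambda=2\max(C_1,C_3)/\epsilon$. If $\zeta(0)\ge1+\epsilon$, then $\zeta$ increases at rate at least $\epsilon/2$ throughout this interval. This gives $\zeta(\Lambda)>C_1$, contradicting (16). Thus $\zeta(0)<1+\epsilon$, and $A(s_*,h_2)\ge s_*/(1+\epsilon)\ge(1-\epsilon)s_*$. ∎

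### D. The critical isotherm and finite-size scaling

Fix $\kappa\in(0,1)$ with $\kappa\le\theta$. Choose $w\in(0,1)$ so small that

$$b_w:=\frac{(1+2w)^2}{(1+w)(2+w)}<2^{-\kappa}.$$

This is possible because $b_w\to1/2$ as $w\to0$. Call $\mu>0$ *admissible at $s$* if

$$\Phi\big(s,(1+w)s\mu\big)\le\mu,\qquad\text{that is,}\qquad A\big(s,(1+w)s\mu\big)\ge(1+w)s.$$

Every $\mu\ge1$ is admissible. Since $A$ is increasing in $h$, any number larger than an admissible one is admissible.

Suppose that $\mu$ is admissible at $2s$, with $s\ge Ds_N$ and $D$ given by Lemma 5 for $\epsilon=w^2$. Equation (18) with $b=s$ gives

$$A(s,h_+)\ge(1+2w)s,\qquad h_+=(1+2w)s\mu.$$

Lemma 5 gives

$$A(s,h_-)\ge(1-w^2)s,\qquad h_-=Ds^{1+\theta/2}.$$

The weight $\vartheta=(1+w)/(2+w)$ satisfies $\vartheta(1+2w)+(1-\vartheta)(1-w^2)=1+w$. By Lemma 4,

$$A(s,h)\ge(1+w)s\qquad\text{at }h^2=\vartheta h_+^2+(1-\vartheta)h_-^2.$$

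Hence $\mu_{\rm new}=h/((1+w)s)$ is admissible at $s$, and

$$\mu_{\rm new}^2\le b_w\mu^2+D^2s^\theta. \tag{19}$$

This recursion locates the boundary $m=3/2$. Each time $s$ is halved, the first term shrinks by a factor close to $1/2$ and the second by $2^{-\theta}$. The second is the slower one exactly when $\theta<1$, that is, when $m>3/2$.

Since $2^\kappa b_w<1$ and $\kappa\le\theta$, induction in (19) shows that, for a large constant $C_4$, the value $\mu=C_4s^{\kappa/2}$ is admissible at every $s=2^{-j}s_0\ge Ds_N$.

Now raise the rates from $\lambda^s$ to the actual rates $\lambda_N$ of the ring. By (4) we may take $b=s+2C_0N^{-a}$ in (18). This is at most $(1+w/2)s$ once $s\ge C_5N^{-a}$, for a suitable $C_5\ge DC_2$. For these $s$ the magnetization $\Phi_N$ of the full ring satisfies

$$\Phi_N\big(\tfrac w2C_4s^{1+\kappa/2}\big)\le C_4s^{\kappa/2}.$$

Monotonicity in $h$ fills the gaps between these fields. After adjusting the constant, we obtain

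$$\Phi_N(h)\le Ch^{\kappa/(2+\kappa)}\qquad\text{for }h\ge N^{-a(1+\kappa/2)}. \tag{20}$$

A large ring dominates any fixed interval. On $\mathbb Z$ we therefore have $\Phi(h)\le Ch^{\kappa/(2+\kappa)}$ for all $h>0$. In particular $\Phi(0+)=0$, which completes (a).

*Upper bounds in (b) and (c).* For $m>3/2$ take $\kappa=\theta$. Then $\kappa/(2+\kappa)=(2-m)/m$, and (20) holds down to $h=N^{-m/2}$. At that field, (10) gives

$$[\langle M\rangle]\le\Phi_N(h)+\frac1{Nh}\le CN^{-(2-m)/2}.$$

Equation (9) then gives $\chi_N\le CN^{m-1}$.

For $m\le3/2$ every $\kappa<1$ is allowed, so $\Phi(h)\le h^{1/3-o(1)}$. At $m=3/2$ the choice $h=N^{-(2+\kappa)/4}$ gives $[\langle M\rangle]\le CN^{-\kappa/4}$ and $\chi_N\le CN^{1-\kappa/2}$.

*Lower bounds in (b) and (c).* On the ring, $[\langle S^2\rangle_0]\ge V(\lfloor N/2\rfloor)\ge cN^m$. Together with (9), this gives

$$\chi_N\ge cN^{m-1},\qquad[\langle M\rangle]\ge cN^{-(2-m)/2}. \tag{21}$$

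On an interval of $n$ vertices, (9), (10) and Lemma 3 give $n\Phi(h)\ge cn^{m/2}-1/h$. Taking $n$ to be a large constant multiple of $h^{-2/m}$ yields $\Phi(h)\ge ch^{(2-m)/m}$.

*Other temperatures.* Let $m>3/2$ and let $K$ be arbitrary. The proof of (21) used only that $\varphi(k)\ge1$ for all $k$. In that case $N^{1/4}[\langle M\rangle]\to\infty$. Otherwise $\varphi(k)<1$ for some $k$. By (4), the corresponding quantity on the ring converges to $\varphi(k)$. Then $\chi_N$ is bounded by (12), and $N^{1/4}[\langle M\rangle]\to0$. This completes (b) and (c).

*Typical networks.* The finite-size scaling in (b) is not caused by rare samples. Markov's inequality bounds $N^{-m}\langle S^2\rangle_0$ from above in probability. For the other direction, cut the ring into $L\ge2$ arcs, whose internal networks are independent. By (9) and the Paley–Zygmund inequality, each arc has $\langle S^2\rangle_0\ge c(N/L)^m$ with probability at least $1/12$. The whole ring satisfies this bound with probability at least $1-(11/12)^L$.

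### E. The susceptibility above the transition temperature

Part (d) combines Lemma 3 with the fluctuation argument of Chayes, Chayes, Fisher and Spencer [24]. Let $K_c/2\le K\le K_c$, and let $Y=\langle S^2\rangle_0$ on an interval of $n\ge5$ vertices.

Assign to each pair $e$ a path $P$ of long-range pairs that joins its ends. If $e$ is long-range, take $P=\{e\}$. Otherwise take two pairs of lengths 2 and 3. Let $Y_P^0$, $Y_P^K$ and $Y_P^\infty$ be the values of $Y$ when the couplings on $P$ are set to $0$, $K$ and $\infty$.

Making the coupling on $e$ infinite increases $Y$ by $\langle S^2;\sigma_e\rangle_0/(1+\langle\sigma_e\rangle_0)$. Hence

$$\langle S^2;\sigma_e\rangle_0\le2(Y_P^\infty-Y_P^0)\le2t^{-2}(Y_P^K-Y_P^0).$$

The last step holds because, when $P$ is present, all of it is FK-open with probability at least $t^2$.

If $P$ has two pairs, insert them one at a time. Their probabilities are fixed numbers in $(0,1)$, and each serves boundedly many nearest-neighbor pairs. Summing over the connections $e$ and averaging, we obtain

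$$\partial_KV(n)\le C\sum_{e\ \text{long-range}}p_e(1-p_e)\,[Y_e^K-Y_e^0]=C\,\mathrm{Cov}(Y,\mathcal N),$$

where $\mathcal N$ is the number of long-range connections. Its variance is at most $Cn$, and $[Y^2]\le3V(n)^2$ by (9). Thus $\partial_K\ln V(n)\le C\sqrt n$.

With $n=\lceil(K_c-K)^{-2}\rceil$, the value of $V(n)$ at $K$ is within a constant factor of its value at $K_c$. Therefore $\chi\ge V(n)/n\ge cn^{a}$. This proves (d) and completes the proof of the theorem. ∎

## IV. Conclusion

The Ising model on a network with independent distance-dependent connections has a continuous transition with $\eta=3-m$ for all $1<m<2$. For $3/2<m<2$ it has the exponents (2), at every density of shortcuts. In this range the mean-field description of Ref. [4] fails: at $T_c$ the quantity $N^{1/4}[\langle M\rangle]$ grows as $N^{(2m-3)/4}$. At $m=1.6$ this is only $N^{0.05}$, which may explain why simulated curves appear to cross at one point. The combination that stays of order one is $N^{(2-m)/2}[\langle M\rangle]$.

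The exponents (2) are those predicted for the pure chain, but the thermal behavior appears to differ. If $\gamma$ exists, part (d) gives $\gamma\ge1+(2m-3)$. The non-rigorous expansion for the pure chain [5] gives the smaller value $\gamma=1+\frac23(2m-3)+\cdots$ near $m=3/2$.

Three questions are not settled here. For $m<3/2$ we prove only $\delta\le3$, and not the expected mean-field equality. For $m>3/2$ we do not determine $\bar\nu$ itself. Finally, we expect the same exponents when every vertex sends out exactly one shortcut, as in the simulations of Ref. [4], but the proof of Lemma 1 does not apply under that constraint.
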